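\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Partial regularity of Newtonian minimizers]{Partial regularity of energy minimizing Newtonian maps into arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
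We prove that energy minimizing maps from a noncollapsed $\RCD(K,n)$ space without boundary into any closed Riemannian manifold are locally Lipschitz outside a closed set of codimension two. For simply connected targets the codimension is three. On general doubling spaces with a Poincar\'e inequality, partial regularity holds for all domains exactly when the target is simply connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The variational study of homotopy classes has two halves: one finds a map of least energy, and one shows that it is regular. Between compact Riemannian manifolds neither half needs a curvature assumption. Minimizers with prescribed action on the fundamental group were found by Schoen and Yau, Burstall and White \cite{SY,Bu,Wh}. Schoen and Uhlenbeck \cite{SU} proved that minimizers are smooth outside a closed set of codimension three; see also Hardt and Lin \cite{HL} and Luckhaus \cite{Lu}.

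Soultanis \cite{S1} began to develop the first half for Newtonian maps on doubling spaces with a Poincar\'e inequality, and obtained minimizers for certain aspherical targets in \cite{S2}. In \cite{S1} nonpositive curvature of the target is regarded as practically unavoidable in a nonsmooth theory. The regularity theory has largely followed this view. Harmonic maps into CAT(0) spaces are locally Lipschitz on Alexandrov spaces \cite{ZZ} and on $\RCD$ spaces \cite{Gi,MS}, and Gennaioli \cite{Ge} has treated maps into small balls of CAT($\kappa$) spaces. For general closed targets the closest results known to us are those of Shi \cite{Sh} for bounded measurable metrics, and of Lin \cite{Li} and Ge, Jiang and Zhang \cite{GJZ} for Alexandrov spaces. These domains have bi-Lipschitz charts on their regular part, so Euclidean comparison maps can be transplanted to them. The charts provided by a lower Ricci bound are only bi-H\"older, and they do not preserve finiteness of the energy.

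Here we prove partial regularity on noncollapsed $\RCD$ spaces with no assumption on the target. We also determine what remains true under a Poincar\'e inequality alone.

\subsection{Main results}
Throughout, $N\subset\R^\nu$ is a closed connected Riemannian manifold. The domain $(X,d,\mu)$ is a \emph{Poincar\'e space}: it is complete, geodesic and infinitesimally Hilbertian, and the doubling condition and the weak $(1,2)$-Poincar\'e inequality hold for balls of radius at most $1$. Every $\RCD(K,n)$ space with $n<\infty$ is of this kind. Such a space is \emph{noncollapsed} if $\mu=\Ha^n$, and we then assume $n\ge2$. It has \emph{no boundary} if no tangent cone is a half-space.

For a Newtonian map $u=(u^1,\dots,u^\nu)$ and a ball $B$ of radius $r$ put
\[ |du|^2=\sum_i g_{u^i}^2,\qquad e_u(B)=r^2\fint_B|du|^2\,d\mu, \]
where $g_f$ is the minimal weak upper gradient of $f$. A map $u\in N^{1,2}_{loc}(\Omega;N)$ is a \emph{minimizer} in the open set $\Omega$ if $\int_B|du|^2\le\int_B|dv|^2$ whenever $\overline B\subset\Omega$ and $v\in N^{1,2}_{loc}(\Omega;N)$ equals $u$ outside $B$. It is a \emph{local minimizer} if it is a minimizer near each point. The \emph{singular set} $\Sigma_u$ is the complement in $\Omega$ of the largest open set on which $u$ has a continuous representative.

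\subsubsection*{First part: Sections 2--4.} Our main result is the following.

\begin{theorem}\label{main}
Let $u$ be a local minimizer from an open subset of a noncollapsed $\RCD(K,n)$ space $X$ into any closed manifold $N$. Then $u$ is locally Lipschitz outside $\Sigma_u$, and $\Ha^{n-2}(\Sigma_u\cap\Reg)=0$ for an open set $\Reg\subset X$ which is independent of $u$ and contains all regular points of $X$. If $X$ has no boundary, then $\dim_\Ha\Sigma_u\le n-2$.
\end{theorem}

It follows from an $\varepsilon$-regularity theorem. Since the constants involve neither sectional curvature nor injectivity radius, this is of interest for smooth domains too.

\begin{theorem}\label{eps}
There are positive constants $\delta=\delta(n)$, $\varepsilon=\varepsilon(n,N)$ and $C=C(n,N)$ with the following property. Let $B=B(x,r)$ be a ball in a noncollapsed $\RCD(K,n)$ space such that
\begin{equation}\label{vol}
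Kr^2\ge-\delta,\qquad \Ha^n(B)\ge(1-\delta)\omega_nr^n.
\end{equation}
If $u$ is a minimizer in $B$ with $e_u(B)\le\varepsilon$, then $|du|^2\le C\fint_B|du|^2$ almost everywhere in $B(x,\delta r/10)$.
\end{theorem}

The idea is to transport \emph{areas} through the chart instead of energies. Areas obey the coarea inequality, which needs only the Lipschitz half of the bi-H\"older estimate. In this way we show that the image of a random geodesic triangle bounds a disc in $N$ whose expected area is controlled by the energy. Conformal reparametrization turns these areas back into energies, and the discs are assembled into a comparison map along the nerve of a Whitney cover.

The use of Lipschitz maps to $\R^n$ in place of bi-Lipschitz charts goes back to Semmes \cite{Se}, who produced curves in this way. Conformal reparametrization is Morrey's device, and the random projections are those of Federer and Fleming. The passage from comparison maps to energy decay follows \cite{SU,HL}.

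\subsubsection*{Second part: Sections 5--6.} The Ricci bound cannot be replaced by a Poincar\'e inequality.

\begin{theorem}\label{PI}
The following conditions on $N$ are equivalent.
\begin{itemize}
\item[(a)] $N$ is simply connected.
\item[(b)] On every Poincar\'e space, every local minimizer $u$ into $N$ is locally H\"older continuous outside $\Sigma_u$, and $\Sigma_u$ has zero $2$-capacity.
\item[(c)] On every Poincar\'e space, every minimizer into $N$ is continuous on some nonempty open set.
\end{itemize}
\end{theorem}

The role of simple connectivity in (a)$\Rightarrow$(b) is familiar from \cite{HL}. For these targets we recover the full Schoen--Uhlenbeck bound, which $x/|x|$ shows to be sharp.

\begin{theorem}\label{three}
Let $N$ be simply connected. Then every local minimizer on an open subset of a noncollapsed $\RCD(K,n)$ space, with or without boundary, satisfies $\dim_\Ha\Sigma_u\le n-3$. If $n=2$, then $\Sigma_u$ is empty.
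\end{theorem}

Finally we return to homotopy classes. Let $X$ be compact and $\varphi:X\to N$ Lipschitz. Put $H=\varphi_*\pi_1(X)$, and let $\widehat X\to X$ be the covering associated with $\ker\varphi_*$, whose deck group is $H$. Denote by $[\varphi]$ the set of maps $u\in N^{1,2}(X;N)$ which lift to an $H$-equivariant map $\hat u\in N^{1,2}_{loc}(\widehat X;\widetilde N)$. Equivalently, $(\varphi,u)$ lifts to the diagonal cover of $N\times N$. For nonpositively curved $N$ this is the $2$-quasihomotopy class of $\varphi$ \cite[Theorem 1.6]{S1}.

\begin{corollary}\label{class}
Let $X$ be a compact noncollapsed $\RCD(K,n)$ space without boundary, and let $N$ be any closed manifold. Every class $[\varphi]$ contains a map of least energy. Each such map is locally Lipschitz outside a closed set of dimension at most $n-2$.
\end{corollary}

\subsection*{Outline} The rest of this section lists the results we quote. Section 2 contains the area estimate and Section 3 the comparison maps. Theorems \ref{main} and \ref{eps} are proved in Section 4, Theorems \ref{PI} and \ref{three} in Section 5, and Corollary \ref{class} in Section 6.

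\subsubsection*{Notation and convention} Integrals over $X$ are taken against $\mu$. Outside Section 5.2, the balls in our estimates have radius at most $\min\{1,\diam X/10\}$ before any rescaling. Constants $c,C$ depend on $N$ and on the data of $X$ unless otherwise indicated. We write $\Lip f(x)$ for the pointwise upper Lipschitz constant and $\E$ for expectation. Put $N_t=\{y:\dist(y,N)\le t\}$. We fix $\tau>0$ so small that the nearest point projection $\Pi$ onto $N$ is smooth near $N_{10\nu\tau}$.

\subsection{Poincar\'e spaces}
For the following see \cite{BB,HKST}. The last assertion is due to Jiang \cite{Ji}.

\begin{fact}\label{linear}
There are $q>2$ and $\alpha_0\in(0,1]$ such that, for every ball $B$,
\[ \Big(\fint_B|f-f_B|^q\Big)^{1/q}\le Ce_f(B)^{1/2}. \]
For $f\in N^{1,2}_0(B)$ the term $f_B$ may be omitted. The Dirichlet problem for harmonic functions in $B$ is solvable and obeys the maximum principle. A harmonic function $h$ in $B$ satisfies
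\[ \osc_{\theta B}h\le C\theta^{\alpha_0}e_h(B)^{1/2},\qquad 0<\theta\le 1/2. \]
On an $\RCD(K,n)$ space, $\|\,|dh|\,\|^2_{L^\infty(\frac12B)}\le C\fint_B|dh|^2$, and so $\alpha_0=1$.
\end{fact}

\subsection{Lower Ricci bounds}
An $\RCD(K,n)$ space supports a $(1,1)$-Poincar\'e inequality \cite{Raj}. Almost every pair of points $x,y$ is joined by a unique geodesic $\gamma_{xy}:[0,1]\to X$ \cite{GRS}. The measure contraction property gives the following.

\begin{fact}\label{geod}
If $x,y$ are independent and uniformly distributed in $B$, then for every $t$ the point $\gamma_{xy}(t)$ lies in $2B$ and its law is at most $C\mu/\mu(B)$.
\end{fact}

Let $X$ be noncollapsed. We call an open set $U$ \emph{flat} if every ball contained in $U$, once rescaled to be $B(x,1)$, has measure comparable to $1$ (with constants depending only on $n$) and admits a homeomorphism $\phi$ onto an open subset of $\R^n$ such that $\phi(x)=0$, the image contains $B^n(0,3/4)$, and
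\begin{equation}\label{chart}
\tfrac34\,d(y,z)^{1+1/(2n)}\le|\phi(y)-\phi(z)|\le\tfrac54\,d(y,z).
\end{equation}

\begin{fact}\label{reif}
There is $\delta=\delta(n)>0$ such that \eqref{vol} implies that $B(x,\delta r)$ is flat.
\end{fact}

This combines the Bishop--Gromov inequality and volume rigidity \cite{DG} with the canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite{CJN}, in its $\RCD$ version \cite{BNS,HP}. We let $\Reg$ be the union of the balls $B(x,\delta r)$ over all $x,r$ satisfying \eqref{vol}. It contains all regular points. Hence $\dim_\Ha(X\setminus\Reg)\le n-2$ if $X$ has no boundary \cite{DG}.

\section{Filling areas}

\subsection{Loops in the target}
For a rectifiable loop $\alpha$ in $N$ let $\ell(\alpha)$ be its length. Let $A(\alpha)\in[0,\infty]$ be the infimum of $\int|\partial_1v\wedge\partial_2v|$ over Lipschitz maps $v$ from the closed unit disc $D$ to $N$ whose boundary values parametrize $\alpha$. Projecting cones and straight homotopies by $\Pi$ gives
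\begin{align}
A(\alpha)&\le C\ell(\alpha)^2&&\text{if }\ell(\alpha)\le\tau,\label{small}\\
A(\alpha)&\le A(\beta)+C\|\alpha-\beta\|_\infty(\ell(\alpha)+\ell(\beta))&&\text{if }\|\alpha-\beta\|_\infty\le\tau.\label{near}
\end{align}

We shall have to estimate $A$ from discs that are merely continuous. The tool is a lemma of Rad\'o \cite{Ra}, which is used for a similar purpose in \cite{MW}.

\begin{lemma}\label{rado}
Let $F$ be a continuous map from an open subset of $\R^2$ to $\R^2$. For all but countably many $y$, every isolated point of $F^{-1}(y)$ has index $0$ or $\pm1$.
\end{lemma}
\begin{proof}
Fix a closed disc $V$ with rational centre and radius, and an integer $k\ge2$. It suffices to show that the set of values having exactly one preimage in $V$, interior and of index $\pm k$, is discrete. Let $y$ be such a value and $y'$ another one very close to it. In complex notation $F-y=h^k$ and $F-y'=h'^k$ on $V$, with $h,h'$ continuous and $h'/h$ close to $1$ on $\partial V$. If $\zeta\ne1$ is a $k$-th root of unity, then $h-\zeta h'$ has winding number $\pm1$ along $\partial V$. It therefore vanishes somewhere in $V$, and this forces $y=y'$.
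\end{proof}

\begin{lemma}\label{count}
Let $f:D\to N_\tau$ be continuous, with $\alpha=f|_{\partial D}$ Lipschitz. Put
\[ M(f)=\sum_{i<j}\int_{\R^2}\#\{z\in D:(f^i(z),f^j(z))=y\}\,dy. \]
Then $A(\Pi\circ\alpha)\le C(\ell(\alpha)^2+M(f))$.
\end{lemma}
\begin{proof}
By \eqref{small} we may assume $\ell(\alpha)\ge c$, and we may assume $M(f)<\infty$. For $a\in[0,\tau]^\nu$ consider the cubical grid with vertex set $a+\tau\Z^\nu$. Its dual skeleton $P_a$ of codimension two is a union of planes, each given by fixing two coordinates. The Federer--Fleming retraction $\rho_a$ of $\R^\nu\setminus P_a$ onto the $1$-skeleton preserves every cube and satisfies $|D\rho_a|\le C/\dist(\cdot,P_a)$.

By Fubini's theorem we can choose $a$ so that $\alpha$ misses $P_a$ and
\[ \#f^{-1}(P_a)\le CM(f),\qquad \ell(\rho_a\circ\alpha)\le C\ell(\alpha). \]
We may also require that each point of $f(D)\cap P_a$ lies on just one of the planes. Indeed, once two coordinates of $a$ are fixed generically, only finitely many points of $D$ are mapped to the corresponding planes, and the other coordinates of $a$ can be chosen to avoid them. By Lemma \ref{rado} we may further require that all these intersections have index $0$ or $\pm1$.

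Remove a small disc around each point of $f^{-1}(P_a)$. On the rest, $\rho_a\circ f$ takes values in a graph. It can be replaced there by a homotopic Lipschitz map into the graph, still equal to $\rho_a\circ\alpha$ on $\partial D$, and such a map has zero area. Each small circle is sent to the boundary of one square of the grid with degree $0$ or $\pm1$, so it can be filled with area at most $\tau^2$. Finally, the straight homotopy from $\alpha$ to $\rho_a\circ\alpha$ has area at most $C\ell(\alpha)\le C\ell(\alpha)^2$. The resulting disc lies in $N_{10\nu\tau}$, and we project it by $\Pi$.
\end{proof}

The next lemma converts area into energy, and then spreads the energy evenly.

\begin{lemma}\label{disc}
Let $\Delta$ be the standard triangle. Let $\alpha:\partial\Delta\to N$ have constant speed on each edge, length $\ell$ and $A=A(\alpha)<\infty$. Then $\alpha$ has a random Lipschitz extension $V:\Delta\to N$ with $\diam V(\Delta)\le C\ell$ and
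\[ \E\,(\Lip V(z))^2\le C(\ell^2+A)\quad\text{for every }z\in\Delta. \]
\end{lemma}
\begin{proof}
If $\ell\le\tau$, take the projected cone. Otherwise the diameter bound is automatic. Identify $\Delta$ with $D$ by a bi-Lipschitz map, and let $t>0$ be a small absolute constant. Choose a Lipschitz map $v:\mathbb C\to N$ with $v(z)=\alpha(z/|z|)$ for $|z|\ge t$ and with area at most $A+1$ on $tD$. Add a small multiple of the Euclidean metric to the pull-back metric of $v$, so that $tD$ has area at most $A+2$.

By the measurable Riemann mapping theorem there is a quasiconformal map $\Psi(z)=z+O(1/z)$ of $\mathbb C$ which is conformal for this metric on $tD$ and holomorphic outside $tD$. Then
\[ \int_{\Psi(D)}|\nabla(v\circ\Psi^{-1})|^2\le 2(A+2)+C\ell^2\le C(\ell^2+A). \]
By the area theorem, $\Psi$ is $Ct^2$-close to the identity in $C^1$ on $\{|z|\ge1/2\}$. Interpolating with the identity gives a $2$-bi-Lipschitz homeomorphism $\chi$ of $\mathbb C$ equal to $\Psi$ on $\{|z|\ge3/4\}$. The map $v\circ\Psi^{-1}\circ\chi$ is continuous, has energy at most $C(\ell^2+A)$ on $D$, and equals $v$ on $\{|z|\ge3/4\}$. Mollifying and projecting, we obtain a Lipschitz map $V_0$ with the same energy bound which equals $v$ on $\{|z|\ge4/5\}$.

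Let $\zeta$ be a cut-off function equal to $1$ on $\frac9{10}D$ and to $0$ on $\partial D$. Put $V(z)=V_0(z+\zeta(z)a)$, with $a$ uniformly distributed in $\frac1{20}D$. For $|z|<9/10$ the expectation is bounded by a multiple of the energy of $V_0$. For $|z|\ge9/10$ we have $\Lip V(z)\le C\ell$.
\end{proof}

\subsection{Maps admitting fillings}

\begin{definition}\label{fill}
A map $u\in N^{1,2}(U;N)$ \emph{admits $\Lambda$-fillings in $U$} if there is a measurable choice of rectifiable paths $\alpha_{xy}$ from $u(x)$ to $u(y)$, defined for almost all pairs, such that whenever $50B\subset U$,
\[ \fint_B\fint_B\fint_B\big[\ell(\alpha_{xy})^2+A(\alpha_{xy}\alpha_{yz}\alpha_{xz}^{-1})\big]\,d\mu(x)\,d\mu(y)\,d\mu(z)\le\Lambda\,e_u(50B). \]
\end{definition}

\begin{lemma}\label{easy}
If $N$ is simply connected, or if $u(U)$ has sufficiently small diameter, then $u$ admits $C$-fillings in $U$.
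\end{lemma}
\begin{proof}
Let $\alpha_{xy}$ be a shortest path, so that $\ell(\alpha_{xy})\le C|u(x)-u(y)|$. The loops that occur satisfy $A\le C\ell^2$. For short loops this is \eqref{small}. For the others it follows from \eqref{near} and the Arzel\`a--Ascoli theorem, since they are contractible and have bounded length. Now apply the Poincar\'e inequality of Fact \ref{linear}.
\end{proof}

The following proposition is the central step of the paper.

\begin{proposition}\label{key}
Let $U$ be a flat open subset of a noncollapsed $\RCD(K,n)$ space, and let $N$ be arbitrary. Every $u\in N^{1,2}(U;N)$ admits $C$-fillings in $U$, with $\alpha_{xy}=u\circ\gamma_{xy}$.
\end{proposition}
\begin{proof}
Let $50B\subset U$. Rescale so that $10B=B(x_0,1)$, and put $E=\int_{50B}|du|^2$, which is comparable to $e_u(50B)$. Let $\gamma:[0,3]\to2B$ be the geodesic triangle whose vertices are three independent uniform points of $B$. By Fact \ref{geod}, every $f\in N^{1,2}(10B)$ is almost surely absolutely continuous along $\gamma$, and
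\begin{equation}\label{along}
\E\int_0^3\big(|f\circ\gamma|^2+|(f\circ\gamma)'|^2\big)\le C\int_{2B}(f^2+g_f^2).
\end{equation}
The same holds for the derivative terms alone, so $\E\,\ell(u\circ\gamma)^2\le CE$. It remains to prove that $\E A(u\circ\gamma)\le CE$.

\medskip\noindent\emph{Step 1: a random disc.} Let $\phi$ be the chart \eqref{chart} on $10B$. Then $\phi(2B)\subset B^n(0,1/4)$, and the preimage of the closure of this ball lies in $5B$. Choose $b$ uniformly in $B^n(0,1/4)$, independently of $\gamma$, and put
\[ \Gamma(s,t)=(1-t)\phi(\gamma(s))+tb,\qquad (s,t)\in[0,3]\times[0,1]. \]
This map is $C$-Lipschitz. The map $\phi^{-1}\circ\Gamma$ descends to a continuous disc in $5B$ bounded by $\gamma$.

Fix $s$ and let $t$ be uniform. Given $\gamma(s)=y$, the point $\Gamma(s,t)$ has density at most $C|w-\phi(y)|^{1-n}$ at $w\in\R^n$. By \eqref{chart}, the set $\{y:|w-\phi(y)|<\rho\}$ has measure at most $C\rho^{\,n/(1+1/(2n))}$, and this exponent exceeds $n-1$. Hence
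\[ \sup_w\int_{2B}|w-\phi(y)|^{1-n}\,d\mu(y)\le C. \]
Together with Fact \ref{geod}, this shows that $\Gamma(s,t)$ has bounded density.

Now divide the parameter rectangle into squares of side comparable to $\rho\le1$, and let $T\subset\R^n$ have diameter at most $\rho$. A square whose image meets $T$ is mapped into the $C\rho$-neighbourhood of $T$. The expected number of such squares is therefore at most $C\rho^{n-2}$. Sum this over coverings of a compact set $Z\subset\R^n$, and use Fatou's lemma as the coverings become fine. We obtain
\begin{equation}\label{hit}
\mathbb P\big(\Gamma^{-1}(Z)\ne\varnothing\big)\le C\Ha^{n-2}_\infty(Z),\qquad \E\,\#\Gamma^{-1}(Z)\le C\Ha^{n-2}(Z).
\end{equation}

\medskip\noindent\emph{Step 2: Lipschitz truncation.} The $(1,1)$-Poincar\'e inequality and the maximal theorem give a function $G:10B\to[0,\infty]$ with $\int_{10B}G^2\le CE$ and
\[ |u(y)-u(z)|\le d(y,z)(G(y)+G(z)). \]
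Extend $u$ from $\{G\le\lambda\}$ to a $C\lambda$-Lipschitz map $u_\lambda:X\to\R^\nu$. As $\lambda\to\infty$ we have $\lambda^2\mu(G>\lambda)\to0$, and $u_\lambda\to u$ in $N^{1,2}(10B)$.

Put $Z_\lambda=\{y\in\overline{5B}:\dist(u_\lambda(y),N)\ge\tau\}$. For large $\lambda$, each ball $B(y,c/\lambda)$ with $y\in Z_\lambda$ lies in $\{G>\lambda\}$. So $Z_\lambda$ is covered by at most $C\lambda^n\mu(G>\lambda)$ balls of radius $C/\lambda$. Since $\phi$ is Lipschitz,
\[ \Ha^{n-2}_\infty(\phi(Z_\lambda))\le C\lambda^2\mu(G>\lambda)\to0. \]
By \eqref{hit}, the continuous disc $f_\lambda=u_\lambda\circ\phi^{-1}\circ\Gamma$ lies in $N_\tau$ with probability tending to $1$.

\medskip\noindent\emph{Step 3: counting.} Let $F=(u_\lambda^i,u_\lambda^j)$. Eilenberg's inequality \cite[2.10.25]{Fe} states that
\[ \int_{\R^2}^*\Ha^{n-2}(S\cap F^{-1}(y))\,dy\le CL^2\Ha^n(S) \]
if $F$ is $L$-Lipschitz on $S$. Apply it with $L=2^{k+1}$ to the sets $\{2^{k-1}<G\le\min(2^k,\lambda)\}$, $k\in\Z$, and with $L=C\lambda$ to $\{G>\lambda\}$. On $\{G=0\}$ the map is constant. Summing, and using \eqref{hit} and the Lipschitz bound for $\phi$, we get
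\[ \E M(f_\lambda)\le C\sum_{i<j}\int_{\R^2}\Ha^{n-2}\big(\overline{5B}\cap F^{-1}(y)\big)\,dy\le C\int_{10B}\min(G,\lambda)^2\le CE. \]

By Step 2 and \eqref{along}, along a suitable sequence $\lambda\to\infty$ the following holds almost surely: $f_\lambda$ eventually lies in $N_\tau$, and $u_\lambda\circ\gamma\to u\circ\gamma$ in $W^{1,2}(0,3)$. Then \eqref{near} and Lemma \ref{count} give
\[ A(u\circ\gamma)\le C\ell(u\circ\gamma)^2+C\liminf_\lambda M(f_\lambda). \]
Fatou's lemma completes the proof.
\end{proof}

\section{Comparison maps}

In this section $X$ is any Poincar\'e space, and constants may depend on $\Lambda$. The result is a substitute for Luckhaus' lemma.

\begin{proposition}\label{comp}
For every $\eta\in(0,1/10)$ there is $\varepsilon(\eta)>0$ with the following property. Let $B$ have radius $r$, let $u$ admit $\Lambda$-fillings in $3B$, and suppose that $y_0\in N$ satisfies
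\[ e_u(3B)+\fint_{3B}|u-y_0|^2\le\varepsilon(\eta). \]
Then there are a concentric ball $B\subset B'\subset2B$ and a map $v\in N^{1,2}(3B;N)$, equal to $u$ outside $B'$, such that
\[ \int_{B'}|dv|^2\le C\eta\int_{3B}|du|^2+\frac{C}{\eta^2r^2}\int_{3B}|u-y_0|^2. \]
The constant $C$ does not depend on $\eta$.
\end{proposition}
\begin{proof}
Assume $B=B(x_0,1)$. For $R\in[3/2,2]$ put $\varrho=R-d(\cdot,x_0)$ and $L=\{0<\varrho<4\eta\}$. Choose $R$ so that
\[ E_L:=\int_L|du|^2\le8\eta\int_{3B}|du|^2, \]
and let $B'=B(x_0,R)$.

\medskip\noindent\emph{Step 1: a map on the nerve.} Take a Whitney family $B_i=B(z_i,r_i)$ in $W=\{0<\varrho<3\eta\}$, with $z_i\in W$ and $r_i=\varrho(z_i)/1000$, such that the balls $\frac12B_i$ cover $W$ and the balls $\frac1{10}B_i$ are disjoint. The balls $200B_i$ lie in $L$ and have bounded overlap. If $B_j$ meets $B_i$, then $r_j$ is comparable to $r_i$ and $B_j\subset4B_i$. Let $(\psi_i)$ be a partition of unity on $W$, with $\psi_i$ supported in $\frac34\overline{B_i}$ and $C/r_i$-Lipschitz. Let $\mathcal K$ be the $2$-skeleton of the nerve of $(B_i)$.

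Choose points $x_i\in B_i$ independently and uniformly. To the edge $i<j$ of $\mathcal K$ assign the path $\alpha_{x_ix_j}$. Each triangle is then assigned a loop. Define
\[ m_i=\fint_{B_i}|u-u(x_i)|^2+\sum\ell^2+\sum A, \]
where the sums run over the edges and the triangles containing $i$. Definition \ref{fill}, applied to $4B_i$, and the Poincar\'e inequality give $\E m_i\le Ce_u(200B_i)$. So we may fix the points $x_i$ in such a way that
\begin{equation}\label{sum}
\sum_i m_i\,\mu(B_i)/r_i^2\le CE_L.
\end{equation}
Parametrize the edges with constant speed and fill each triangle by Lemma \ref{disc}. This gives a random locally Lipschitz map $V:\mathcal K\to N$.

\medskip\noindent\emph{Step 2: a singular map into the nerve.} Let $\omega_i$ be independent and uniform in $[1,2]$, and independent of $V$. For $x\in W$ let $t(x)$ be the fourth largest of the numbers $\omega_i\psi_i(x)$, and put $s(x)=\max_i\omega_i\psi_i(x)-t(x)$. On $\{s>0\}$ define $\pi(x)\in\mathcal K$ by the barycentric coordinates
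\[ \pi_i(x)=\frac{(\omega_i\psi_i(x)-t(x))_+}{\sum_j(\omega_j\psi_j(x)-t(x))_+}, \]
of which at most three are nonzero. We have $\Lip s\le C/\varrho$ and $\Lip\pi\le C/(\varrho s)$.

The largest of the numbers $\omega_i\psi_i(x)$ is at least $c$. If $s(x)<\sigma$ with $\sigma$ small, then four of them, each with $\psi_i(x)\ge c/4$, lie within $\sigma$ of one another. This has probability at most $C\sigma^3$. Hence $\E s(x)^{-2}\le C$.

Put $w=V\circ\pi$ and $I(x)=\{j:x\in B_j\}$. Near $x$, the map $\pi$ takes values in the simplices spanned by $I(x)$. Lemma \ref{disc} therefore gives
\begin{equation}\label{point}
\E(\Lip w(x))^2\le\frac{C}{\varrho(x)^2}\sum_{j\in I(x)}m_j,\qquad |w(x)-u(x_i)|^2\le C\sum_{j\in I(x)}m_j
\end{equation}
for $i\in I(x)$. By \eqref{sum} we can fix $V$ and $(\omega_i)$ so that $s^{-1}\in L^2_{loc}(W)$ and
\begin{equation}\label{layer}
\int_W\Big[(\Lip w)^2+\frac{|w-u|^2}{\varrho^2}\Big]\le CE_L.
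\end{equation}

The maps $\min(ks,1)\,w$, $k\in\mathbb N$, are locally Lipschitz and converge to $w$ almost everywhere. Their gradients are locally bounded by a multiple of $1/s$, uniformly in $k$. Thus $w\in N^{1,2}_{loc}(W;N)$, and $|dw|\le C\Lip w$ almost everywhere.

\medskip\noindent\emph{Step 3: gluing.} A ball $B_j$ which meets $\{\varrho\ge\eta\}$ has radius comparable to $\eta$. For such balls, \eqref{sum} and the hypothesis bound $m_j+|u(x_j)-y_0|^2$ by a multiple of $\varepsilon(\eta)$, the factor depending on $\eta$. If $\varepsilon(\eta)$ is small, \eqref{point} yields $|w-y_0|\le\tau$ on $W\cap\{\varrho\ge\eta\}$. Define
\[ v=\begin{cases}
u&\text{where }\varrho\le0,\\
w&\text{where }0<\varrho\le\eta,\\
\Pi\big(y_0+(2-\varrho/\eta)(w-y_0)\big)&\text{where }\eta\le\varrho\le2\eta,\\
y_0&\text{where }\varrho\ge2\eta.
\end{cases} \]
By \eqref{layer}, the maps $\min\{(k\varrho-1)_+,1\}(v-u)$ are bounded in $N^{1,2}(3B)$, and they converge to $v-u$. So $v\in N^{1,2}(3B;N)$. On $\{\eta\le\varrho\le2\eta\}$ we have
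\[ |dv|\le C\big(|dw|+|w-u|/\varrho+|u-y_0|/\eta\big). \]
The required estimate now follows from \eqref{layer} and the choice of $R$.
\end{proof}

\section{Regularity}

\subsection{Energy decay}
Let $u$ be a minimizer in a neighbourhood of $\overline B$, and let $\xi\in N^{1,2}_0(B;\R^\nu)$ be bounded. Differentiate the energy of $\Pi(u+t\xi)$ at $t=0$ and use $du=D\Pi(u)\,du$. This gives
\begin{equation}\label{EL}
\Big|\int_B\langle du,d\xi\rangle\Big|\le C\int_B|\xi|\,|du|^2.
\end{equation}

\begin{lemma}\label{harm}
There is $\beta>0$ with the following property. Let $h$ be the harmonic map $B\to\R^\nu$ with $u-h\in N^{1,2}_0(B)$. If $e=e_u(B)\le1$, then $\fint_B|u-h|^2\le Ce^{1+\beta}$.
\end{lemma}
\begin{proof}
Assume $B$ has radius $1$. Let $f=u^i-h^i$, and let $T$ be the truncation of $f$ to $[-\sigma,\sigma]$. By \eqref{EL},
\[ \fint_B g_T^2=\fint_B\langle du^i,dT\rangle\le C\sigma e. \]
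Applying Fact \ref{linear} to $T$ and to $f$, we find
\[ \fint_Bf^2\le\fint_BT^2+\sigma^{2-q}\fint_B|f|^q\le C\sigma e+C\sigma^{2-q}e^{q/2}. \]
Take $\sigma=e^{1/4}$.
\end{proof}

\begin{proposition}\label{decay}
Let $0<\alpha<\alpha_0$ and $\Lambda>0$. There are $\varepsilon_0,C>0$ with the following property. If $u$ is a minimizer admitting $\Lambda$-fillings in $B=B(x,r)$ and $e_u(B)\le\varepsilon_0$, then
\[ e_u(B(y,sr))\le Cs^{2\alpha}e_u(B)\qquad\text{for }y\in\tfrac12B,\ 0<s\le\tfrac14. \]
In particular $u$ is locally $\alpha$-H\"older continuous in $\frac12B$.
\end{proposition}
\begin{proof}
Let $B_0$ be a ball with closure in $B$, and put $B_k=3^{-k}B_0$. Write
\[ e_k=e_u(B_k),\qquad o_k=\min_{y_0\in N}\fint_{B_k}|u-y_0|^2. \]
Let $h$ be the harmonic replacement of $u$ in $B_0$, and take for $y_0$ a point of $N$ nearest to the value of $h$ at the centre. If $e_0\le1$, Lemma \ref{harm}, Fact \ref{linear} and doubling give
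\[ o_k\le C\big(9^{-\alpha_0k}+C^ke_0^\beta\big)e_0. \]

By minimality and Proposition \ref{comp},
\[ e_{k+1}\le C_1\eta\,e_k+C\eta^{-2}o_k\qquad\text{provided }e_k+o_k\le\varepsilon(\eta). \]
Fix $\eta$ with $C_1\eta\le1/18$. Given $k_0$, the proviso holds for all $k\le k_0$ once $e_0$ is small enough. Summing the recursion,
\[ e_{k_0}\le C\big(9^{-\alpha_0k_0}+C^{k_0}e_0^\beta\big)e_0, \]
with $C$ independent of $k_0$. Choosing first $k_0$ large and then $e_0$ small, we get $e_{k_0}\le9^{-\alpha k_0}e_0$.

Iterate this, starting from $B_0=B(y,r/4)$. H\"older continuity follows from the Poincar\'e inequality by telescoping the averages of $u$.
\end{proof}

\begin{proposition}\label{lip}
Suppose in addition that $X$ is an $\RCD(K,n)$ space, and take $\alpha=3/4$. Then $|du|^2\le C\fint_B|du|^2$ almost everywhere in $\frac14B$.
\end{proposition}
\begin{proof}
Assume $r=1$ and put $e=e_u(B)\le1$. Let $y\in\frac14B$, and for $k\ge4$ let $h_k$ be the harmonic replacement of $u$ in $B_k=B(y,2^{-k})$. Proposition \ref{decay} and the maximum principle give $|u-h_k|\le C2^{-3k/4}$ and $\fint_{B_k}|du|^2\le C2^{k/2}e$. So \eqref{EL} implies
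\[ \fint_{B_k}|d(u-h_k)|^2=\fint_{B_k}\langle du,d(u-h_k)\rangle\le C2^{-k/4}e. \]
The map $h_{k+1}-h_k$ is harmonic in $B_{k+1}$. By Fact \ref{linear}, $|d(h_{k+1}-h_k)|\le C2^{-k/8}e^{1/2}$ on $B_{k+2}$. Summing over $k$ gives $|dh_k|\le Ce^{1/2}$ on $B_{k+1}$. Therefore $\fint_{B_{k+1}}|du|^2\le Ce$ for all $k$, and the Lebesgue differentiation theorem concludes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{eps}}

\begin{proof}[Proof of Theorem \ref{eps}]
Rescale to $r=1$, so that the data depend only on $n$. By Fact \ref{reif} and Proposition \ref{key}, $u$ admits $C$-fillings in $B(x,\delta)$. The normalized energy of this ball is at most $C\varepsilon$. Apply Proposition \ref{lip} to it.
\end{proof}

\begin{lemma}\label{size}
Let $u$ be a local minimizer which locally admits $\Lambda$-fillings in $U$. Then $\Sigma_u\cap U$ has zero $2$-capacity. If $X$ is a noncollapsed $\RCD(K,n)$ space, then $\Ha^{n-2}(\Sigma_u\cap U)=0$.
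\end{lemma}
\begin{proof}
Let $S$ be a compact subset of $\Sigma_u\cap U$. By Proposition \ref{decay}, every small ball centred on $S$ has $e_u>\varepsilon_0$. In particular $\mu(S)=0$. Let $O\supset S$ be open. There are arbitrarily small disjoint balls $B_i\subset O$, of radii $r_i$, such that the $5B_i$ cover $S$ and
\[ \sum_i\mu(5B_i)/r_i^2\le C\varepsilon_0^{-1}\int_O|du|^2. \]
The right-hand side can be made arbitrarily small. This proves both claims, since $\mu(B_i)$ is locally comparable to $r_i^n$ in the noncollapsed case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{key} and Lemma \ref{size} give $\Ha^{n-2}(\Sigma_u\cap\Reg)=0$. The dimension bound follows from that for $X\setminus\Reg$.

Now let $x\notin\Sigma_u$. By Lemma \ref{easy}, $u$ admits fillings near $x$. For a small ball $B$ centred at $x$, test \eqref{EL} on $2B$ with $\xi=\zeta^2(u-u(x))$, where $\zeta$ is a cut-off function equal to $1$ on $B$. As the oscillation of $u$ is small, the right-hand side is absorbed, and we obtain $e_u(B)\le C(\osc_{2B}u)^2$. This tends to $0$ with the radius. By Proposition \ref{lip}, $u$ is Lipschitz near $x$.
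\end{proof}

The last paragraph applies to every $\RCD(K,n)$ space, collapsed or not. On any Poincar\'e space it shows that $u$ is locally H\"older continuous outside $\Sigma_u$, and that
\begin{equation}\label{zero}
e_u(B(x,r))\to0\quad\text{as }r\to0,\text{ for }x\notin\Sigma_u.
\end{equation}

\section{The role of the fundamental group}

\subsection{Nowhere continuous minimizers}

\begin{proof}[Proof of Theorem \ref{PI}]
The implication (a)$\Rightarrow$(b) follows from Lemmas \ref{easy} and \ref{size} and the preceding remark. Clearly (b) implies (c). Suppose that $N$ contains a smooth noncontractible loop $\sigma:S^1\to N$. We construct a nowhere continuous minimizer.

Let $(O_k)$ be a countable base of $(0,1)^2$. Choose inductively points $a_k,b_k\in\R^2$ at distance $\ell_k>0$, with $\ell_1\le1/10$ and $\ell_{k+1}\le\ell_k/10$, so that $B(a_k,2\ell_k)$ lies in $O_k$ and contains no $a_j$ or $b_j$ with $j<k$. Let $f_k:\R^2\to S^1\subset\mathbb C$ be a rescaled standard dipole. It equals $1$ outside $B(a_k,2\ell_k)$, is smooth away from $a_k$ and $b_k$, has degree one at $a_k$, and satisfies $|\nabla f_k(x)|\le C/\dist(x,\{a_k,b_k\})$. Define a weight $\omega$ by
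\[ \frac1{\omega(x)}=1+\sum_k2^{-k}\big(|x-a_k|^{-1/2}+|x-b_k|^{-1/2}\big). \]
The right-hand side is an $A_1$ weight, being a convergent sum of weights with the same $A_1$ constant. Regard $\omega$ as a function on $\R^3=\R^2\times\R$. Then $\omega\in A_2$, so $X=(\R^3,|\cdot|,\omega\,dx)$ is a Poincar\'e space \cite{FKS}, and its Newtonian space is the weighted Sobolev space \cite{BB}.

We have $\int_{\R^2}|\nabla f_k|^2\omega\le C2^k\ell_k^{1/2}$, and the square roots of these numbers are summable. Hence $f(x,t)=\sigma(\prod_kf_k(x))$ belongs to $N^{1,2}_{loc}(X;N)$. By the direct method there is a map $u$ of least energy on $Q=(0,1)^3$ among those that equal $f$ outside $Q$.

Fix $k$, and let $S_r$ be the circle of radius $r<\ell_k$ around $a_k$. The radii for which $S_r$ meets some $B(a_j,2\ell_j)$ with $j>k$ have measure at most $\sum_{j>k}4\ell_j<\ell_k/2$. For the other radii, $f(\cdot,t)|_{S_r}$ is freely homotopic to $\sigma$. Moreover $\sup_{S_r}1/\omega$ is an integrable function of $r$, because $|r-r_0|^{-1/2}$ is. So for almost every $r$ the map $u$ belongs to the \emph{unweighted} space $W^{1,2}(S_r\times(-1,1);N)$.

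On a surface, such a map is a strong limit of smooth maps into $N$ \cite{SU2}. Consequently the loops $u(\cdot,t)|_{S_r}$ are homotopic to one another for almost all $t$. For $t<0$ they are homotopic to $\sigma$. Thus $u$ has no continuous representative on $O_k\times J$ for any open interval $J\subset(0,1)$. Since $k$ is arbitrary, $\Sigma_u=Q$.
\end{proof}

\subsection{Dimension reduction}
In this subsection $N$ is simply connected. We use the projection of Hardt and Lin in the following form.

\begin{lemma}\label{proj}
After decreasing $\tau$, the following holds. Let $f\in N^{1,2}(U;\R^\nu)$, with $U$ bounded and open, take values in a fixed cube containing $N$. Then there is $v\in N^{1,2}(U;N)$ such that $v=\Pi\circ f$ on $\{f\in N_\tau\}$ and
\[ \int_{\{f\notin N_\tau\}}|dv|^2\le C\int_{\{f\notin N_\tau\}}|df|^2. \]
\end{lemma}
\begin{proof}
The construction in \cite[Section 6]{HL} gives a Lipschitz polyhedron $Z$ of codimension three and a locally Lipschitz retraction $P$ from the complement of $Z$, in a larger cube, onto $N$, with $|DP|\le C/\dist(\cdot,Z)$. We may arrange that $P=\Pi$ on $N_{4\tau}$. Let $\zeta$ be a cut-off function equal to $0$ on $N_\tau$ and to $1$ outside $N_{2\tau}$. Put $v=P(f+\zeta(f)a)$ with $|a|\le\tau$. Since $\dist(\cdot,Z)^{-2}$ is locally integrable, averaging gives an $a$ for which the estimate holds. Membership in $N^{1,2}$ follows as in Step 2 of Proposition \ref{comp}, with $s=\dist(f+\zeta(f)a,Z)$.
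\end{proof}

Let $u$ be a minimizer in $2B$, where $B$ has radius $r$, and let $r\le s<t<2r$. Apply the lemma to the linear interpolation between a point of $N$ on $B_s$ and $u$ outside $B_t$, these being concentric balls of radii $s$ and $t$. Minimality gives
\[ \int_{B_s}|du|^2\le C\int_{B_t\setminus B_s}|du|^2+C(t-s)^{-2}\mu(2B). \]
Hole filling and the standard iteration yield the universal bound
\begin{equation}\label{univ}
e_u(B)\le C.
\end{equation}

\begin{lemma}\label{compact}
Let $u$ be a minimizer near a point $x$ of a noncollapsed $\RCD(K,n)$ space. Let $u_j$ be the same map on the spaces rescaled at $x$ by factors tending to infinity. A subsequence converges locally in $L^2$ to a minimizer $w$ on a tangent cone $Y$, and the energy measures converge weakly. Limits of points of $\Sigma_{u_j}$ belong to $\Sigma_w$.
\end{lemma}
\begin{proof}
We use the stability theory of \cite{GMS,AH}. Under pointed measured convergence, sequences bounded in $N^{1,2}_{loc}$ are precompact in $L^2_{loc}$, the energy is locally lower semicontinuous, and every Sobolev function on the limit is a strong limit of Sobolev functions whose energy densities converge strongly in $L^1$. By \eqref{univ} we may thus assume $u_j\to w$ and $|du_j|^2\mu_j\rightharpoonup m\ge|dw|^2\mu$.

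Let $v$ be an $N$-valued map on $Y$ equal to $w$ outside $B_R$, and let $\sigma>0$. Choose a thin closed annulus $L$ outside $\overline{B_R}$, with outer radius $R'$, such that $m(L)+\int_L|dv|^2\le\sigma$. Let $f_j\to v$ strongly, with values in the fixed cube. Interpolate linearly across $L$ between $f_j$ inside and $u_j$ outside, and apply Lemma \ref{proj}. This gives competitors $v_j$ for $u_j$.

Since $f_j-u_j\to0$ in $L^2(L)$, the annulus contributes at most $C\sigma+o(1)$ to the energy of $v_j$. Inside it, $\dist(f_j,N)\to0$ in measure and $|df_j|^2$ is equi-integrable, while the norm of $D\Pi$ tends to $1$ as one approaches $N$. Hence
\[ m(B_{R'})\le\liminf_j\int_{B_{R'}}|dv_j|^2\le\int_{B_{R'}}|dv|^2+C\sigma. \]
It follows that $w$ is a minimizer. Taking $v=w$ shows that $m=|dw|^2\mu$.

By Lemma \ref{easy} and Proposition \ref{decay}, balls centred on $\Sigma_{u_j}$ have normalized energy greater than a fixed $\varepsilon_0$. This lower bound passes to the limit, and \eqref{zero} gives the last claim.
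\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
For $n=2$ use Lemmas \ref{easy} and \ref{size}. Let $n\ge3$, and suppose $\Ha^s(\Sigma_u)>0$ for some $s>n-3$. We follow Federer's method, as in \cite{SU}. Call a minimizer $w$ \emph{bad} if $\Ha^s(\Sigma_w)>0$. At $\Ha^s$-almost every point of $\Sigma_w$, the upper density of $\Ha^s_\infty$ on $\Sigma_w$ is positive. By Lemma \ref{compact} and the upper semicontinuity of $\Ha^s_\infty$, a bad minimizer has a bad blow-up at each such point.

We first simplify the domain. Tangent cones are noncollapsed $\RCD(0,n)$ metric cones \cite{DG}. Suppose $w$ is bad on $\R^k\times C(Z)$ with $k\le n-3$. The axis $\R^k\times\{o\}$ is $\Ha^s$-null, so we may blow up at a point off the axis. By the splitting theorem, the new domain has the form $\R^{k+1}\times C(Z')$. After finitely many steps the domain is $\R^{n-2}\times C(Z)$, where $Z$ is a circle or an interval.

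Near each of its points, such a space is isometric to a cone of the same type with vertex at that point. Comparison with the radial extension of boundary values gives, for small $r$,
\[ \frac{d}{dr}\Big(r^{2-n}\int_{B_r}|dw|^2\Big)\ge r^{2-n}\int_{\partial B_r}|\partial_rw|^2. \]
So all further blow-ups are homogeneous of degree zero.

Suppose a bad homogeneous minimizer is invariant under a factor $\R^k$ with $k\le n-3$. Blow it up at a point outside this factor. The result is bad, homogeneous and invariant under $\R^{k+1}$. We arrive at a bad minimizer which is invariant under $\R^{n-2}$ and homogeneous on the remaining two-dimensional cone. Its energy is locally finite, so it is constant. This is a contradiction.
\end{proof}

\section{Homotopy classes and further discussion}

To apply Theorem \ref{main} to $[\varphi]$ we must know that local modifications do not leave the class.

\begin{lemma}\label{lift}
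Let $50B$ be flat. Every $v\in N^{1,2}(50B;N)$ has a lift $\tilde v\in N^{1,2}_{loc}(B;\widetilde N)$. Two such lifts over a connected open set differ by a deck transformation.
\end{lemma}
\begin{proof}
By Proposition \ref{key} there is $x\in B$ such that $\alpha_{xy}\alpha_{yz}\alpha_{xz}^{-1}$ is contractible for almost all $y,z\in B$. Fix a point above $v(x)$, and let $\tilde v(y)$ be the endpoint of the corresponding lift of $\alpha_{xy}$. Then $d(\tilde v(y),\tilde v(z))\le\ell(\alpha_{yz})$. By Fact \ref{geod},
\[ \fint_{B'}\fint_{B'}d(\tilde v(y),\tilde v(z))\le Cr'\fint_{2B'}|dv| \]
for every ball $B'\subset B$ of radius $r'$. Thus $\tilde v$ has a Newtonian representative \cite[Section 10.3]{HKST}.

Let $\tilde v,\tilde v'$ be two lifts and $g$ a deck transformation. For small $c>0$, the Sobolev function $\min\{c,d(\tilde v,g\tilde v')\}$ takes only the values $0$ and $c$. By the Poincar\'e inequality it is locally constant, and the last claim follows.
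\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
The existence argument is the one of \cite{SY}. The group $H$ acts cocompactly on the geodesic space $\widehat X$, so it has a finite generating set $S$. Let $\hat u_j$ be the equivariant lifts of a minimizing sequence. By the Poincar\'e inequality there are $g_j\in\pi_1(N)$ such that $g_j\hat u_j$ is bounded in $L^2_{loc}$. Then, for $h\in S$, the elements $g_jhg_j^{-1}$ move a base point of $\widetilde N$ by a bounded amount. After passing to a subsequence they do not depend on $j$, so $g_1^{-1}g_j$ centralizes $H$. The maps $g_1^{-1}g_j\hat u_j$ are therefore $H$-equivariant. By the Rellich--Kondrachov theorem and lower semicontinuity, they subconverge to the lift of a map of least energy in $[\varphi]$.

Let $u$ be any such map. Take a small ball $B$ which is evenly covered by $\widehat X$ and for which $50B$ is flat, and let $\phi$ be its chart. Suppose $v=u$ outside $\frac15B$. By \eqref{chart}, $\frac15B\subset\{|\phi|<1/4\}$. Lemma \ref{lift} gives a lift of $v$ over $B$ which agrees with $\hat u$ on the connected set $\{1/4<|\phi|<1/2\}$. Replace $\hat u$ by this lift over $\{|\phi|<1/2\}$, equivariantly. This shows that $v\in[\varphi]$.

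Thus $u$ is a local minimizer in $\Reg$. By Theorem \ref{main} it is locally Lipschitz outside the closed set $(X\setminus\Reg)\cup\Sigma_u$, which has dimension at most $n-2$.
\end{proof}

Two natural questions are not answered here. The first is whether the bound $n-3$ holds for all targets. On $\Reg$ it does when $\pi_1(N)$ is finite, by Lemma \ref{lift} and Theorem \ref{three} applied to $\widetilde N$. For infinite $\pi_1(N)$ we have no substitute for \eqref{univ}.

The second concerns collapsed $\RCD$ spaces. For simply connected targets, Theorem \ref{PI} and Section 4 give local Lipschitz continuity outside a closed set of zero capacity. For other targets, Propositions \ref{comp} and \ref{decay} reduce the problem to the existence of fillings in the sense of Definition \ref{fill}.

\end{document}
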